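\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\title[Koszulness of the Torelli Lie algebra]
{A Kac--Moody obstruction to the Koszulness of the Torelli Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ad}{\mathop{\mathrm{ad}}\nolimits}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
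\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\begin{abstract}
We prove that the Torelli Lie algebra of a surface of genus $g$ is not Koszul for any $g\ge 3$.
This settles the fixed genus case of a question of Hain and Looijenga.
The obstruction is an explicit homology class of dimension $g-1$ and degree $g$.
It belongs to an infinite family which comes from an affine Kac--Moody algebra,
and it survives to the Torelli group, which is therefore not formal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge 3$.
We write $\M_g$ for its mapping class group, and $\M_{g,*}$, $\M_{g,1}$ for the variants
in which a point or an embedded disk is kept fixed.
The {\it Torelli groups} $\I_g$, $\I_{g,*}$, $\I_{g,1}$ are the kernels of their actions on
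$H=H_1(\Sigma_g;\Q)$. The intersection number of $x,y\in H$ is written $x\cdot y$,
and $\Sp=\Sp(H)$ is the group preserving it.
The lower central series $\{\Gamma_k\I_g\}$ gives the {\it Torelli Lie algebra}
\[
\ft_g=\bigoplus_{k=1}^\infty \ft_g(k),\qquad \ft_g(k)=(\Gamma_k\I_g/\Gamma_{k+1}\I_g)\otimes\Q ,
\]
and likewise $\ft_{g,*}$ and $\ft_{g,1}$. By Johnson \cite{j,j3}, we have
$\ft_{g,1}(1)=\wedge^3H$ and $\ft_g(1)=\wedge^3H/H$.
These Lie algebras are generated in degree $1$, so the action of $\Sp(2g,\Z)$ on them
extends to an algebraic action of $\Sp$.

Let $\mathcal{L}_g$ be the free Lie algebra on $H$ modulo the symplectic element $\omega_0$.
The Johnson homomorphisms $\tau_g(k)$ of \cite{j,morita93} take values in the graded Lie algebra $\fh_g$
of positive degree derivations of $\mathcal{L}_g$ modulo inner ones.
Hain \cite{haint} proved that their rational image $\fm_g\subset\fh_g$ is generated in degree $1$.
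He also studied the graded Lie algebra $\fu_g$ of the prounipotent radical of the relative completion of $\M_g$.
These objects are connected by $\Sp$-equivariant surjections
\begin{equation}\label{eq:chain}
\ft_{g,1}\longrightarrow\ft_{g,*}\longrightarrow\ft_g\longrightarrow\fu_g\longrightarrow\fm_g .
\end{equation}

The homology of a positively graded Lie algebra $\g$ inherits the grading.
We write $H_j(\g)(k)$ for the part of {\it dimension} $j$ and {\it degree} $k$.
The Lie algebra $\g$ is {\it Koszul} if $H_j(\g)(k)=0$ whenever $j\ne k$.
Two basic problems about \eqref{eq:chain} are the following.
\begin{itemize}
\item[(1)] Decide whether these Lie algebras are Koszul.
\item[(2)] Compare their cohomology with that of $\I_g$ and $\M_g$.
\end{itemize}

Problem (1) goes back to Hain and Looijenga \cite[Question 9.14]{hl}; see also \cite[\S 1.7]{hain}.
Hain \cite{haint,hain3} showed that $\ft_g$ and $\fu_g$ have quadratic presentations for $g\ge4$,
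while cubic relations are needed for $g=3$.
Garoufalidis and Getzler \cite{gg} computed the stable character of the Torelli Lie algebra under the assumption of Koszulness.
Kupers and Randal-Williams \cite{KRW} and Felder, Naef and Willwacher \cite{FNW} then proved
that $\ft_{g,1}$ and $\fu_g$ are Koszul in degrees at most $g/3$.
Naef and Willwacher \cite{NW} deduced the injectivity of the Johnson homomorphism in the same range.
These theorems depend on stable invariant theory and give no information in high degrees.
As far as we know, problem (1) has not been decided for any fixed genus $g\ge4$.

Concerning problem (2), Hain's quadratic presentations show that $\I_g$ is $1$-formal for $g\ge4$.
For an algebraic representation $V$ of $\Sp$, the extension of the first Johnson homomorphism to $\M_g$ induces a map
\[
\left(\wedge^*\fu_g(1)^*\otimes V\right)^{\Sp}\longrightarrow H^*(\M_g;V).
\]
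Its image is called the {\it tautological} part.
For $V=\Q$ it is the algebra of Mumford--Morita--Miller classes, by Kawazumi and Morita \cite{km};
for general $V$ see Petersen, Tavakol and Yin \cite{pty}.
If $\fu_g$ were Koszul, every class coming from $H^*(\fu_g)$ would be tautological.

The aim of this paper is to answer (1) negatively in every genus, and to show that the obstruction
is visible in the cohomology of $\I_g$ and $\M_g$.
Our method has some resemblance to the determination of the first Galois obstruction by
Morita, Sakasai and Suzuki \cite{mss}. We explain this in the next section, after stating the results.

Irreducible representations of a symplectic group are labeled by Young diagrams as in \cite{fh}. For example,
\[
H=[1],\quad \wedge^2H=[1^2]\oplus[0],\quad \wedge^3H=[1^3]\oplus[1],\quad \fh_g(1)=[1^3],\quad \fh_g(2)=[2^2].
\]
For a Young diagram $\mu$, we write $[k,\mu]$ for the diagram obtained by putting a row of length $k$ on top of $\mu$.
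Given a symplectic basis $\{x_1,y_1,\ldots,x_g,y_g\}$ with $x_i\cdot y_i=1$, we set
\[
H'=\langle x_i,y_i\,;\, i\ge2\rangle,\qquad H''=\langle x_i,y_i\,;\, i\ge3\rangle .
\]

\section{Statement of the main results}\label{sec:results}

We treat all the Lie algebras in \eqref{eq:chain} at once.

\begin{definition}
A graded Lie algebra $\g$ with an action of $\Sp$ is of {\it Torelli type} if the map
$\ft_{g,1}\to\fm_g$ factors through $\Sp$-equivariant graded surjections $\ft_{g,1}\to\g\to\fm_g$.
\end{definition}

The following is our answer to problem (1).

\begin{thm}\label{th:main}
Let $g\ge3$ and let $\g$ be of Torelli type. Then
\[
H_{g-1}(\g)(g)\supset[g^21^{g-2}].
\]
In particular, none of $\ft_{g,1},\ft_{g,*},\ft_g,\fu_g,\fm_g$ is Koszul.
\end{thm}

For $g=3$, this class is a cubic relation, in agreement with \cite{hain3}.
For every $g$, it is the first member of an infinite family, which we now describe.

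Put $h=g-1$. Decompose $\mathfrak{sl}(H')=\fs_0\oplus\fs_1$, where $\fs_0=\mathfrak{sp}(H')$ and $\fs_1$
consists of the traceless operators which are self-adjoint for the intersection form.
With $u$ a variable of degree $1$, define
\[
\fn=\fs_1u\oplus\fs_0u^2\oplus\fs_1u^3\oplus\fs_0u^4\oplus\cdots\subset\mathfrak{sl}(H')[u].
\]
This is the positive part of a twisted affine Kac--Moody algebra.
Let $\mathcal{A}_h$ be the set of integer vectors $\nu=(\nu_1>\cdots>\nu_h>0)$ such that
$\pm\nu_1,\ldots,\pm\nu_h$ represent all the nonzero residue classes modulo $2h$.
It contains $\rho=(h,h-1,\ldots,1)$. For $\nu\in\mathcal{A}_h$, set
\begin{align*}
k(\nu)&=\frac{1}{4h}\sum_{i=1}^h(\nu_i^2-\rho_i^2),\\
j(\nu)&=\sum_{i<l}\left(\left\lfloor\frac{\nu_i-\nu_l}{2h}\right\rfloor
+\left\lfloor\frac{\nu_i+\nu_l}{2h}\right\rfloor\right)
+\sum_{i}\left\lfloor\frac{\nu_i}{2h}\right\rfloor .
\end{align*}
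A Young diagram occurring in $\g(k)$ or in $H_j(\g)(k)$ has first row of length at most $k$
(see Section \ref{sec:normal}). We call an irreducible component {\it leading} if this length is exactly $k$.

\begin{thm}\label{th:km}
Let $g\ge3$ and let $\g$ be of Torelli type. Then $\fn$ is a retract of the graded Lie algebra $\g$.
If $\g(1)=[1^3]$, as is the case for $\ft_g$, $\fu_g$ and $\fm_g$, then the following hold.

\noindent
$\mathrm{(i)}$ The leading part of $\g(k)$ is a single copy of $[k1^2]$ for odd $k$, and of $[k2]$ for even $k$.

\noindent
$\mathrm{(ii)}$ The leading part of $H_j(\g)(k)$ is
\[
\bigoplus_{\nu\in\mathcal{A}_h,\ j(\nu)=j,\ k(\nu)=k}[k,\nu-\rho].
\]
\end{thm}

For $\g=\fm_g$, part (i) goes back to Asada and Nakamura \cite{an}.
Its validity for $\ft_g$ and $\fu_g$ means that the Johnson homomorphism is injective on leading components
in every degree and every genus. Table \ref{tab:lead} illustrates part (ii).

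\begin{table}[h]
\caption{Leading components of $H_j(\ft_g)$; the degree is the length of the first row}
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\noalign{\hrule height0.8pt}
 & $j=1$ & $j=2$ & $j=3$ & $j=4$\\
\hline
$g=3$ & $[1^3]$ & $[3^21]$ & $[4^2],\ [542]$ & $[651],\ [74^2]$\\
\hline
$g=4$ & $[1^3]$ & $[2^21^2]$ & $[32^3],\ [4^21^2]$ & $[542^2],\ [5^21]$\\
\noalign{\hrule height0.8pt}
\end{tabular}
\end{center}
\label{tab:lead}
\end{table}

\begin{cor}\label{cor:cd}
Let $g\ge3$ and let $\g$ be of Torelli type. For every $j\ge g-1$, there is some $k>j$ with $H_j(\g)(k)\ne0$.
In particular, $\g$ has infinite cohomological dimension.
\end{cor}

\begin{remark}
By \cite{haint}, the Malcev Lie algebra of $\I_g$ and the Lie algebra of the prounipotent radical
of the relative completion are the completions of $\ft_g$ and $\fu_g$.
The virtual cohomological dimension of $\M_g$ is $4g-5$ by Harer \cite{harer}.
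Hence Corollary \ref{cor:cd} shows that the comparison maps
\[
H^*(\ft_g)\longrightarrow H^*(\I_g;\Q),\qquad
\bigoplus_V\left(H^*(\fu_g)\otimes V\right)^{\Sp}\longrightarrow\bigoplus_V H^*(\M_g;V)
\]
have infinite dimensional kernels in every genus $g\ge3$. Here $V$ runs over the irreducible representations of $\Sp$.
\end{remark}

The class in Theorem \ref{th:main}, on the other hand, survives under these maps.
We call a group {\it formal} if its classifying space is formal over $\Q$ in the sense of Sullivan \cite{sullivan}.

\begin{thm}\label{th:formal}
Let $g\ge3$.

\noindent
$\mathrm{(i)}$ None of the Torelli groups $\I_g,\I_{g,*},\I_{g,1}$ is formal.

\noindent
$\mathrm{(ii)}$ The group $H^{g-1}(\M_g;[g^21^{g-2}])$ contains a class which is not tautological.
\end{thm}

Theorem \ref{th:main} shows that the linear Koszul range of \cite{KRW,FNW} is optimal up to a factor of $3$.
We do not determine the exact degree in which Koszulness first fails; see Question \ref{q:first}.

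We now describe the method, beginning with a comparison. In \cite{mss}, the first Galois obstruction is recognized as an invariant element
which normalizes the Johnson image. Three observations make this effective there.
By generation in degree $1$, a normalizing condition need only be tested against the degree $1$ part.
By equivariance, it need only be tested on highest weight vectors.
Finally, the resulting contractions depend polynomially on $g$.
Here we consider subspaces normalized by the degree $1$ part, and obtain two small quotients of $\g$.
In the smaller one, equivariance shows that an $\Sp(H'')$-invariant element $z$ of degree $2$
centralizes the generators. This element carries the obstruction.
The genus enters through a single contraction with value $g-2-n$, and the obstruction appears where this value vanishes.

Some further ingredients are well known.
Retracts attached to faces of a polytope are a standard tool for toric rings \cite{ohh}.
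Heisenberg algebras are standard examples for the failure of Koszulness and formality \cite{san,macinic}.
Abelian cycles have long been used to detect the cohomology of Torelli groups; see for example \cite{sakasai,lindell}.
The homology of $\fn$ is given by the theorem of Garland and Lepowsky \cite{gl}.

The paper is arranged as follows. The two quotients are defined in \S\ref{sec:normal}.
In \S\ref{sec:heis}, we identify the smaller one with a Heisenberg algebra.
In \S\ref{sec:loop}, we write down the homology of $\fn$ and deduce a presentation of it.
In \S\ref{sec:proofs}, we identify the larger quotient and prove the theorems.

\section{Subspaces normalized by the degree one part}\label{sec:normal}

From now on, $\g$ is of Torelli type. It is generated by $\g(1)$, which is $\wedge^3H$ or $[1^3]$.
Fix a symplectic basis of $H$. We give $x_i$ the weight $\epsilon_i$ and $y_i$ the weight $-\epsilon_i$,
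and take $\epsilon_i\pm\epsilon_l$ $(i<l)$ and $2\epsilon_i$ as the positive roots.
For $p=1,2$, the {\it $p$-height} of a weight $(\lambda_1,\ldots,\lambda_g)$ is $\lambda_1+\cdots+\lambda_p$.

The weights of $\wedge^3H$ have $p$-height at most $p$. Therefore the weights of $\g(k)$ have $p$-height at most $pk$,
and so do the weights of the degree $k$ part of the chain complex $\wedge^*\g$. We write
\[
\g(k)=\g^{(p)}(k)\oplus\fii^{(p)}(k),
\]
where the first summand is the sum of the weight spaces of $p$-height exactly $pk$,
and the second is the sum of the remaining ones.
Let $\g^{(p)}$ and $\fii^{(p)}$ be the direct sums over all $k$, and let $\pi_p\colon\g\to\g^{(p)}$ be the projection.

\begin{lem}\label{lem:face}
$\mathrm{(i)}$ The subspace $\fii^{(p)}$ is an ideal and $\g^{(p)}$ is a subalgebra.
Hence $\pi_p$ is a homomorphism, and $\g^{(p)}$ is generated in degree $1$.

\noindent
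$\mathrm{(ii)}$ The inclusion identifies $H_j(\g^{(p)})(k)$ with the part of $H_j(\g)(k)$ of $p$-height $pk$.

\noindent
$\mathrm{(iii)}$ The multiplicity of $[k,\mu]$ in $\g(k)$, resp.\ in $H_j(\g)(k)$, equals the multiplicity of
the $\Sp(H')$-module $[\mu]$ in $\g^{(1)}(k)$, resp.\ in $H_j(\g^{(1)})(k)$.
\end{lem}

\begin{proof}
(i) Heights add under the bracket. Thus $\g^{(p)}$ is a subalgebra, and $[\g(1),\fii^{(p)}(k)]\subset\fii^{(p)}(k+1)$.
The normalizer of $\fii^{(p)}$ is a subalgebra containing $\g(1)$, so it is all of $\g$.
Finally, $\g^{(p)}\cong\g/\fii^{(p)}$ is a quotient of a Lie algebra generated in degree $1$.

(ii) The boundary operator preserves weights. A wedge product of homogeneous weight vectors of total degree $k$
has $p$-height $pk$ if and only if every factor lies in $\g^{(p)}$.

(iii) The positive roots involving $\epsilon_1$ raise the $1$-height, so their root vectors annihilate the part of maximal $1$-height.
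The other positive roots are those of $\Sp(H')$.
Hence a vector of $1$-height $k$ in degree $k$ is a highest weight vector for $\Sp$
if and only if it is one for $\Sp(H')$. For homology, combine this with (ii).
\end{proof}

In degree $1$, these subalgebras are given by
\begin{equation}\label{eq:deg1}
\g^{(2)}(1)=x_1\wedge x_2\wedge H'',\qquad
\g^{(1)}(1)\cong
\begin{cases}
x_1\wedge\wedge^2H' & (\g(1)=\wedge^3H),\\
x_1\wedge\wedge^2_0H' & (\g(1)=[1^3]),
\end{cases}
\end{equation}
where $\wedge^2_0H'\subset\wedge^2H'$ is the kernel of the contraction.
Indeed, the summand $[1]\subset\wedge^3H$ has no vector of $2$-height $2$,
and its part of $1$-height $1$ is spanned by $x_1\wedge\omega_0$.

\section{The Heisenberg quotient}\label{sec:heis}

We determine $\g^{(2)}$ by projecting a family of commuting mapping classes to it.

Let $\{a_1,b_1,\ldots,a_g,b_g\}$ be the homology classes of a standard system of curves on $\Sigma_g$, with $a_i\cdot b_i=1$.
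Choose disjoint simple closed curves $\gamma_0,\ldots,\gamma_{g-2}$, all homologous to $a_g$, such that
$\gamma_{i-1}\cup\gamma_i$ bounds a subsurface $S_i$ of genus $1$ carrying $a_i,b_i$ for $1\le i\le g-2$.
We take the $S_i$ to have disjoint interiors and to miss the fixed disk.
Let $\gamma\subset S_1$ bound a one-holed torus carrying $a_1,b_1$. With $T$ denoting Dehn twists, put
\[
f_i=T_{\gamma_i}T_{\gamma_{i-1}}^{-1}\quad(1\le i\le g-2),\qquad t=T_\gamma .
\]
These $g-1$ elements of $\I_{g,1}$ commute with each other.
We need three facts about them.
\begin{itemize}
\item The class of $f_i$ in $\ft_{g,1}(1)$ is $\bar f_i=\pm\, a_g\wedge a_i\wedge b_i$ (Johnson \cite{j}).
\item The square $t^2$ lies in $\Gamma_2\I_{g,1}$ (Johnson \cite{j3}).
Let $\bar t\in\ft_{g,1}(2)$ be half of its class.
\item The image $\tau_g(2)(t)$ of $\bar t$ in $\fm_g$ is a nonzero multiple of the image of $(a_1\wedge b_1)^2$
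under the equivariant surjection $S^2(\wedge^2H)\to\fh_g(2)=[2^2]$ (Morita \cite[Proposition 1.1]{morita89}).
\end{itemize}
We use the same symbols $\bar f_i,\bar t$ for their images in $\g$.
They commute in $\g$, because the group elements commute.

All symplectic bases are conjugate under $\Sp$, so we may choose $\{x_i,y_i\}$ to suit these curves. Set
\begin{align*}
y_1&=b_g+a_1-a_{g-1}, & y_2&=b_1+\cdots+b_{g-1},\\
x_3&=b_1+a_g, & x_{i+2}&=b_i\quad(2\le i\le g-2).
\end{align*}
These $g$ vectors are linearly independent and pairwise orthogonal, so they extend to a symplectic basis $\{x_i,y_i\}$.
We fix such a basis for the rest of the paper and put
\[
e_i=x_1\wedge x_2\wedge x_i,\qquad e_i'=x_1\wedge x_2\wedge y_i\qquad(3\le i\le g).
\]

\begin{lem}\label{lem:proj}
We have $\pi_2(\bar f_i)=\pm e_{i+2}$ for $1\le i\le g-2$, and $z:=\pi_2(\bar t)\ne0$.
\end{lem}

\begin{proof}
Let $\iota_v$ denote contraction with the linear form $w\mapsto w\cdot v$.
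For $\theta\in\wedge^3H$, we have $\pi_2(\theta)=x_1\wedge x_2\wedge\theta''$,
where $\theta''$ is the $H''$-component of $\iota_{y_2}\iota_{y_1}\theta$. Now
\[
\iota_{y_1}(a_g\wedge a_i\wedge b_i)=
\begin{cases}
a_1\wedge b_1-a_g\wedge a_1 & (i=1),\\
a_i\wedge b_i & (2\le i\le g-2).
\end{cases}
\]
Applying $\iota_{y_2}$ gives $b_1+a_g=x_3$ in the first case and $b_i=x_{i+2}$ in the second.

Similarly, $\iota_{y_2}\iota_{y_1}(a_1\wedge b_1)=\iota_{y_2}a_1=1$.
Thus the component of $(a_1\wedge b_1)^2$ of $2$-height $4$ is $(x_1\wedge x_2)^2$.
The kernel of $S^2(\wedge^2H)\to[2^2]$ is $\wedge^4H\oplus[1^2]\oplus[0]$, whose weights have $2$-height at most $2$.
Hence $z$ has nonzero image in $\fm_g$.
\end{proof}

\begin{prop}\label{prop:heis}
The Lie algebra $\g^{(2)}$ is a Heisenberg algebra of dimension $2g-3$. More precisely,
\[
\g^{(2)}=(x_1\wedge x_2\wedge H'')\oplus\Q z,
\]
the element $z$ is central, and there is a constant $c\ne0$ such that
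\[
[x_1\wedge x_2\wedge v,\ x_1\wedge x_2\wedge w]=c\,(v\cdot w)\,z\qquad(v,w\in H'').
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:face} (i) and \eqref{eq:deg1}, the bracket is an $\Sp(H'')$-equivariant surjection
$\wedge^2H''\to\g^{(2)}(2)$. If $g=3$, the source is the trivial representation.
If $g\ge4$, the source is $[1^2]\oplus[0]$, and $x_3\wedge x_4$ is a highest weight vector of $[1^2]$.
Applying $\pi_2$ to $[\bar f_1,\bar f_2]=0$ gives $[e_3,e_4]=0$, so the bracket vanishes on $[1^2]$.
In both cases, it factors through the contraction $\wedge^2H''\to\Q$.
Since $\g^{(2)}(2)$ contains $z\ne0$, it is spanned by $z$, and we obtain the formula for the bracket.

In particular, $z$ is $\Sp(H'')$-invariant. Its centralizer in $\g^{(2)}(1)$ is therefore a submodule of the irreducible module $H''$.
Applying $\pi_2$ to $[\bar f_1,\bar t\,]=0$ gives $[e_3,z]=0$.
Hence $z$ commutes with all of $\g^{(2)}(1)$, and $\g^{(2)}(k)=0$ for $k\ge3$.
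\end{proof}

It follows that $\g^{(2)}\to\fm_g^{(2)}$ is an isomorphism. We denote this Lie algebra by $\fk$.
Let $\{e_i^*,e_i'^*,z^*\}$ be the basis dual to $\{e_i,e_i',z\}$.

\begin{lem}\label{lem:cocycle}
The cochain $\alpha=e_3^*\wedge\cdots\wedge e_g^*\wedge z^*$ of $\fk$ is a cocycle.
The chain $\zeta=e_3\wedge\cdots\wedge e_g\wedge z$ is a cycle, and $\alpha(\zeta)=1$.
\end{lem}

\begin{proof}
The forms $e_i^*,e_i'^*$ are closed, and $dz^*=-c\,\Omega$ with $\Omega=\sum_{i=3}^g e_i^*\wedge e_i'^*$.
For $\beta_n=e_3^*\wedge\cdots\wedge e_{n+2}^*$, we thus have $d(\beta_n\wedge z^*)=\pm c\,\beta_n\wedge\Omega$.
The form $\beta_n\wedge\Omega$ is a sum of $g-2-n$ distinct monomials,
and its contraction with the bivector dual to $\Omega$ is $\pm(g-2-n)\beta_n$.
So $\beta_n\wedge z^*$ is closed exactly when $n=g-2$, in which case it is $\alpha$.
The chain $\zeta$ is a cycle because its factors commute.
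\end{proof}

\section{Homology of the twisted loop algebra}\label{sec:loop}

In this section we may extend scalars to $\mathbb{C}$. Recall that $h=g-1\ge2$.
The decomposition $\mathfrak{sl}(H')=\fs_0\oplus\fs_1$ defines the affine Kac--Moody algebra of type $A_{2h-1}^{(2)}$,
which is called $D_3^{(2)}$ when $h=2$; see \cite[Theorem 8.3]{kac}.
Write $\eta_i$ for the weight of $x_{i+1}$ under $\Sp(H')$, and $\delta$ for the weight of $u$. The real roots are
\[
n\delta\pm\eta_i\pm\eta_l\quad(i<l),\qquad 2n\delta\pm2\eta_i\qquad(n\in\Z),
\]
and the simple roots are
\[
\alpha_0=\delta-\eta_1-\eta_2,\qquad \alpha_i=\eta_i-\eta_{i+1}\ (1\le i<h),\qquad \alpha_h=2\eta_h .
\]
The Lie algebra $\fn$ is the nilradical of the parabolic subalgebra whose Levi factor has simple roots $\alpha_1,\ldots,\alpha_h$.
We normalize the invariant form so that the $\eta_i$ are orthonormal.
A Weyl vector $\hat\rho$ satisfies $2(\hat\rho,\alpha_i)=(\alpha_i,\alpha_i)$ for all $i$.
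Thus its finite part is $\rho=(h,\ldots,1)$, and $(\hat\rho,\delta)=2h$.

For an element $w$ of the affine Weyl group $W$, let $\Phi_w$ be the set of positive roots $\beta$ with $(w\hat\rho,\beta)<0$.
Its cardinality is the length of $w$, and its elements sum to $\hat\rho-w\hat\rho$.
Let $W^1$ be the set of those $w$ for which $\Phi_w$ consists of roots of $\fn$.
We use the following extension of Kostant's theorem.

\begin{thm}[Garland--Lepowsky {\cite[Theorem 8.6]{gl}}]\label{th:gl}
As a module over the Levi factor, $H_j(\fn)$ is the direct sum, over the elements $w\in W^1$ of length $j$,
of the irreducible modules with lowest weight $\hat\rho-w\hat\rho$.
\end{thm}

\begin{prop}\label{prop:hom}
As an $\Sp(H')$-module,
\[
H_j(\fn)(k)=\bigoplus_{\nu\in\mathcal{A}_h,\ j(\nu)=j,\ k(\nu)=k}[\nu-\rho].
\]
\end{prop}

\begin{proof}
Let $\nu$ be the finite part of $w\hat\rho$. On finite parts, $W$ acts as the group generated by the reflections in the walls
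\[
\nu_i\pm\nu_l\in2h\Z,\qquad \nu_i\in2h\Z .
\]
This group is generated by the signed permutations and the translations by $2h\,(n_1,\ldots,n_h)$ with $n_i\in\Z$ and $\sum n_i$ even.
It acts simply transitively on the alcoves, and $\rho$ lies on no wall. Hence $\nu$ determines $w$.

Each vector in the orbit of $\rho$ has coordinates congruent to $1,\ldots,h$ modulo $2h$, up to order and signs.
Conversely, every such integer vector lies in the orbit.
Indeed, the parity of $\sum n_i$ can be changed by reversing the sign of the coordinate $h$ of $\rho$, since $-h=h-2h$.
The condition $w\in W^1$ says that $\nu$ is strictly dominant. So $w\mapsto\nu$ is a bijection $W^1\to\mathcal{A}_h$.

For $w\in W^1$, the set $\Phi_w$ consists of the roots
\begin{equation}\label{eq:inv}
\begin{aligned}
&n\delta-(\eta_i\pm\eta_l) &&\text{with } i<l \text{ and } 0<2hn<\nu_i\pm\nu_l,\\
&2n\delta-2\eta_i &&\text{with } 0<2hn<\nu_i .
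\end{aligned}
\end{equation}
Their number is $j(\nu)$. Write $w\hat\rho=\hat\rho+(\nu-\rho)-k\delta$.
The equality $(w\hat\rho,w\hat\rho)=(\hat\rho,\hat\rho)$ reads $|\nu|^2-4hk=|\rho|^2$, so $k=k(\nu)$.
The corresponding summand in Theorem \ref{th:gl} has degree $k$ and lowest $\Sp(H')$-weight $\rho-\nu$.
It is therefore $[\nu-\rho]$.
\end{proof}

\begin{cor}\label{cor:pres}
The Lie algebra $\fn$ is the quotient of the free Lie algebra on $\fn(1)$ by the ideal generated by an irreducible $\Sp(H')$-submodule $R$.
If $h\ge3$, then $R=[21^2]$ lies in degree $2$. If $h=2$, then $R=[31]$ lies in degree $3$.
\end{cor}

\begin{proof}
Minimal generators and relations of $\fn$ are given by $H_1(\fn)$ and $H_2(\fn)$.
Let $s_i$ be the reflection in $\alpha_i$. An element of $W$ other than $1$ lies in $W^1$ if and only if all its reduced expressions begin with $s_0$.
The only simple root other than $\alpha_0$ which is not orthogonal to $\alpha_0$ is $\alpha_2$.
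Hence the elements of $W^1$ of length $1$ and $2$ are $s_0$ and $s_0s_2$. The first gives $H_1(\fn)=\fn(1)$.
For the second, the roots in $\Phi_w=\{\alpha_0,s_0\alpha_2\}$ have the sum
\[
\alpha_0+s_0\alpha_2=
\begin{cases}
2\delta-2\eta_1-\eta_2-\eta_3 & (h\ge3),\\
3\delta-3\eta_1-\eta_2 & (h=2).
\end{cases}
\]
By complete reducibility, $H_2(\fn)$ lifts to a submodule $R$ of the ideal of relations.
\end{proof}

\begin{cor}\label{cor:off}
For $\nu\in\mathcal{A}_h$, we have $k(\nu)>j(\nu)$ if and only if $\nu_1>2h$.
In that case $j(\nu)\ge h$ and $k(\nu)\ge h+1$. Every integer $j\ge h$ is of the form $j(\nu)$ for such a $\nu$.
\end{cor}

\begin{proof}
The number $k(\nu)$ is the sum of the coefficients of $\delta$ in the $j(\nu)$ roots \eqref{eq:inv}.
If $\nu_1<2h$, all these coefficients are $1$. If $\nu_1>2h$, the list contains $2\delta-2\eta_1$
together with the $h-1$ roots $\delta-\eta_1-\eta_l$. This proves the first two assertions.

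The vector $\nu^0=(2h+1,h,h-1,\ldots,2)$ lies in $\mathcal{A}_h$ and has $j(\nu^0)=h$.
Note that $j(\nu)$ is the number of walls separating $\nu$ from $\rho$.
Start at a generic point of the alcove of $\nu^0$ and move in a generic strictly dominant direction.
The ray stays in the dominant chamber, and its first coordinate stays above $2h$.
It crosses infinitely many walls, one at a time. Each crossing raises the number of separating walls by one,
because every positive root of $\Sp(H')$ increases along the ray.
Each alcove met in this way contains a point of $\mathcal{A}_h$, which proves the last assertion.
\end{proof}

\section{Description of the obstructions}\label{sec:proofs}

We begin with the class which obstructs Koszulness.

\begin{proof}[Proof of Theorem $\ref{th:main}$]
The cycle $\zeta=e_3\wedge\cdots\wedge e_g\wedge z$ of $\fk\subset\g$ has dimension $g-1$ and degree $g$.
By Lemma \ref{lem:cocycle}, the cocycle $\pi_2^*\alpha$ takes the value $1$ on it.
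So $\zeta$ is nonzero in $H_{g-1}(\g)(g)$.

The weight of $e_i$ is $\epsilon_1+\epsilon_2+\epsilon_i$, and that of $z$ is $2\epsilon_1+2\epsilon_2$.
Thus $\zeta$ has weight $(g,g,1,\ldots,1)$, and its $2$-height $2g$ is the maximum possible in degree $g$.
It is therefore annihilated by the root vectors which raise the $2$-height.
The remaining positive roots are $\epsilon_1-\epsilon_2$ and those of $\Sp(H'')$.
Their root vectors annihilate $x_1\wedge x_2$, $x_3\wedge\cdots\wedge x_g$ and $z$, and hence $\zeta$.
So $\zeta$ is a highest weight vector, and it generates $[g^21^{g-2}]$.
\end{proof}

Next we compare $\g^{(1)}$ with $\fn$. The map in the following proposition is a specialization of the
graded Magnus representation, which underlies the trace of Morita \cite{morita93}.

\begin{prop}\label{prop:r}
There is an $\Sp(H')$-equivariant graded surjection of Lie algebras $r\colon\g^{(1)}\to\fn$
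which maps $x_1\wedge\wedge^2_0H'$ isomorphically onto $\fn(1)$.
\end{prop}

\begin{proof}
Since $\g^{(1)}\to\fm_g^{(1)}$ is surjective, we may assume that $\g=\fm_g$.
Define the {\it level} of a homogeneous weight vector of $\mathcal{L}_g$ to be its degree minus its $1$-height.
Then $x_1$, $H'$ and $y_1$ have levels $0$, $1$ and $2$, and the relation $\omega_0$ has level $2$.
Hence the parts of $\mathcal{L}_g$ of levels $0$ and $1$ are the same as in the free Lie algebra. They are
\[
\Q x_1\qquad\text{and}\qquad\bigoplus_{n\ge0}(\ad x_1)^nH'\cong H'[u],
\]
where $u$ acts as $\ad x_1$.

An element of $\fm_g^{(1)}(k)$ is represented by a derivation $D$ of degree $k$ and $1$-height $k$.
Such a derivation preserves levels. Since $k\ge1$, it annihilates $x_1$.
It therefore acts on $H'[u]$ as $Au^k$ for some $A\in\mathfrak{gl}(H')$.
The only inner derivations which preserve levels are the multiples of $\ad x_1$, and they act by multiples of $u\,\mathrm{id}$.
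We obtain a homomorphism of Lie algebras
\[
r\colon\fm_g^{(1)}\longrightarrow u\,\mathfrak{gl}(H')[u]\,/\,\Q\,u\,\mathrm{id},
\]
whose target contains $\fn$ as a subalgebra.

Let $a,b\in H'$. Up to a fixed sign, $x_1\wedge a\wedge b$ is the derivation
\[
v\longmapsto(x_1\cdot v)[a,b]+(a\cdot v)[b,x_1]+(b\cdot v)[x_1,a]\qquad(v\in H).
\]
For $v\in H'$, the right-hand side is $\left((b\cdot v)a-(a\cdot v)b\right)u$.
The assignment $a\wedge b\mapsto\left(v\mapsto(b\cdot v)a-(a\cdot v)b\right)$ is an isomorphism
from $\wedge^2H'$ onto the self-adjoint operators, and it carries $\wedge^2_0H'$ onto $\fs_1$.
So $r$ maps $\fm_g^{(1)}(1)$ isomorphically onto $\fn(1)$.
Both Lie algebras are generated in degree $1$, so the image of $r$ is $\fn$.
\end{proof}

\begin{prop}\label{prop:s}
The homomorphism $r$ has an $\Sp(H')$-equivariant graded section $s\colon\fn\to\g^{(1)}$.
If $\g(1)=[1^3]$, then $r$ is an isomorphism.
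\end{prop}

\begin{proof}
Define $s$ on $\fn(1)$ as the inverse of $r\colon x_1\wedge\wedge^2_0H'\to\fn(1)$,
and extend it to the free Lie algebra on $\fn(1)$.
By Corollary \ref{cor:pres}, it suffices to show that $s$ annihilates a highest weight vector $v$ of $R$.

If $g\ge4$, then $s(v)$ lies in $\g(2)$ and has weight $(2,2,1,1,0,\ldots,0)$.
If $g=3$, then $s(v)$ lies in $\g(3)$ and has weight $(3,3,1)$.
In both cases the $2$-height is twice the degree, so $s(v)\in\g^{(2)}$.
By Proposition \ref{prop:heis}, the only weight of $\g^{(2)}(2)$ is $(2,2,0,\ldots,0)$, and $\g^{(2)}(3)=0$.
Hence $s(v)=0$, and $s$ descends to $\fn$. We have $r\circ s=\mathrm{id}$, since this holds on generators.

If $\g(1)=[1^3]$, then $s$ is surjective in degree $1$ by \eqref{eq:deg1}.
It is then surjective in all degrees by Lemma \ref{lem:face} (i).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:km}$]
The homomorphisms $s\colon\fn\to\g$ and $r\circ\pi_1\colon\g\to\fn$ exhibit $\fn$ as a retract of $\g$.
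Suppose that $\g(1)=[1^3]$, so that $\g^{(1)}\cong\fn$.
As $\Sp(H')$-modules, $\fs_1=[1^2]$ and $\fs_0=[2]$.
Thus (i) follows from Lemma \ref{lem:face} (iii), and (ii) follows from the same lemma and Proposition \ref{prop:hom}.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:cd}$]
Since $\fn$ is a graded retract of $\g$, the space $H_j(\fn)(k)$ is a direct summand of $H_j(\g)(k)$.
Now apply Proposition \ref{prop:hom} and Corollary \ref{cor:off} with $h=g-1$.
\end{proof}

We turn to the groups. Let $\fq=\fm_g(1)\oplus\fm_g(2)$ be the quotient of $\fm_g$ by the part of degree at least $3$.
Morita constructed a homomorphism
\[
\rho_2\colon\M_g\longrightarrow\exp(\fq)\rtimes\Sp
\]
lifting the action on $H$; see \cite[\S2]{morita06}.
It can also be obtained from the relative completion of \cite{haint} by choosing a Levi factor.
For $f\in\I_g$, the element $\log\rho_2(f)\in\fq$ has degree $1$ component $\tau_g(1)(f)$.
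If this component vanishes, then $\log\rho_2(f)=\tau_g(2)(f)$.
The map $\pi_2\colon\fm_g\to\fk$ factors through $\fq$.

\begin{proof}[Proof of Theorem $\ref{th:formal}$]
Let $\I$ be one of the three Torelli groups, and let $\varphi$ be the composite
\[
\I\longrightarrow\I_g\xrightarrow{\ \rho_2\ }\exp(\fq)\xrightarrow{\ \pi_2\ }\exp(\fk).
\]
The cochain algebra $\wedge^*\fk^*$ is the minimal model of the classifying space of the nilpotent group $\exp(\fk)$.
Hence $\varphi$ gives a morphism from $\wedge^*\fk^*$ to the Sullivan algebra $A_{PL}(B\I)$ of polynomial forms.
In particular, we get a class $\varphi^*\alpha\in H^{g-1}(\I;\Q)$.

We claim that $\varphi^*\alpha$ does not lie in the subalgebra generated by $H^1(\I;\Q)$.
The commuting elements $f_1,\ldots,f_{g-2},t$ define a homomorphism $\Z^{g-1}\to\I$.
Let $\xi\in H_{g-1}(\I;\Q)$ be the image of the fundamental class. By Lemma \ref{lem:proj}, we have
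\[
\log\varphi(f_i)\in\pm e_{i+2}+\Q z,\qquad \log\varphi(t)=z .
\]
By naturality, it follows that
\[
\langle\varphi^*\alpha,\xi\rangle=\pm\,\alpha\left(\log\varphi(f_1)\wedge\cdots\wedge\log\varphi(f_{g-2})\wedge\log\varphi(t)\right)=\pm1 .
\]
On the other hand, the value on $\xi$ of a product of $g-1$ classes in $H^1(\I;\Q)$ is, up to sign,
the determinant of their values on $f_1,\ldots,f_{g-2},t$.
All these classes vanish on $t$, because $t^2$ lies in the commutator subgroup. So the determinant is zero, and the claim follows.

(i) Suppose that $\I$ is formal. Then $A_{PL}(B\I)$ is connected to $(H^*(\I;\Q),0)$ by a chain of quasi-isomorphisms,
which we may take to induce the identity on cohomology.
Since $\wedge^*\fk^*$ is a minimal algebra, the above morphism can be lifted up to homotopy through this chain \cite{sullivan}.
We obtain a morphism of differential graded algebras
\[
\wedge^*\fk^*\longrightarrow(H^*(\I;\Q),0)
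\]
which sends $\alpha$ to $\varphi^*\alpha$. Its source is generated by $1$-cochains.
So $\varphi^*\alpha$ lies in the subalgebra generated by $H^1(\I;\Q)$, contrary to the claim.

(ii) Put $V=[g^21^{g-2}]$. The cocycle $\pi_2^*\alpha$ of $\fq$ has weight $-(g,g,1,\ldots,1)$.
The argument in the proof of Theorem \ref{th:main}, applied to the negative roots, shows that it is a lowest weight vector.
Its class therefore generates a copy of $V^*$ in $H^{g-1}(\fq)$. The inclusion of this copy is an element of
\[
\left(H^{g-1}(\fq)\otimes V\right)^{\Sp}=H^{g-1}(\exp(\fq)\rtimes\Sp;V),
\]
where the right-hand side is the cohomology of an algebraic group.
Let $\theta\in H^{g-1}(\M_g;V)$ be its pull-back by $\rho_2$.
The restriction of $\theta$ to $\I_g$ lies in $H^{g-1}(\I_g;\Q)\otimes V$,
and a suitable linear form on $V$ sends it to $\varphi^*\alpha$.
For a tautological class, the same procedure yields an element of the subalgebra generated by $H^1(\I_g;\Q)$.
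By the claim, $\theta$ is not tautological.
\end{proof}

\section{Questions}

By \cite{KRW,FNW} and Theorem \ref{th:main}, the smallest degree in which $\ft_{g,1}$ or $\fu_g$ fails to be Koszul
is greater than $g/3$ and at most $g$.
Theorem \ref{th:km} and Corollary \ref{cor:off} show that the leading part of $H_*(\fu_g)$ gives no failure below degree $g$.

\begin{question}\label{q:first}
Is $\fu_g$ Koszul in all degrees less than $g$?
\end{question}

For each $j$, the leading part of $H_j(\fu_g)$ is finite dimensional, since $W$ has only finitely many elements of length $j$.
Our method says nothing about the other components.

\begin{question}
Are $H_j(\fu_g)$ and $H_j(\fm_g)$ finite dimensional for all $j$?
\end{question}

For $\fm_g$ and $j=2$, this asks whether the Johnson image is finitely presented.

Among the classes in Theorem \ref{th:km} (ii), the one indexed by $(2h+1,h,\ldots,2)$ is detected by $\M_g$,
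and those with $j(\nu)>4g-5$ cannot be.

\begin{question}
For which $\nu\in\mathcal{A}_h$ is the corresponding class in
$H^{j(\nu)}(\M_g;[k(\nu),\nu-\rho])$ nonzero?
\end{question}

Finally, the Galois obstructions $\sigma_{2n+1}$ of \cite{hain,mss} are $\Sp$-invariant and normalize the Johnson image.
They therefore act on its homology, preserving the dimension and raising the degree by $4n+2$.
On a Koszul Lie algebra, such an action is necessarily zero. Corollary \ref{cor:cd} removes this reason for vanishing.

\begin{question}
Does some Galois obstruction act nontrivially on the homology of the Johnson image in a fixed genus?
\end{question}

\bibliographystyle{amsplain}

\begin{thebibliography}{30}

\bibitem{an}
M.~Asada, H.~Nakamura,
\textit{On the graded quotient modules of mapping class groups of surfaces},
Israel J.\ Math. 90 (1995), 93--113.

\bibitem{FNW}
M.~Felder, F.~Naef, T.~Willwacher,
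\textit{Stable cohomology of graph complexes},
Selecta Math. 29 (2023), Paper No. 23.

\bibitem{fh}
W.~Fulton, J.~Harris, \textit{Representation Theory},
Graduate Texts in Mathematics 129, Springer-Verlag, 1991.

\bibitem{gl}
H.~Garland, J.~Lepowsky,
\textit{Lie algebra homology and the Macdonald--Kac formulas},
Invent.\ Math. 34 (1976), 37--76.

\bibitem{gg}
S.~Garoufalidis, E.~Getzler,
\textit{Graph complexes and the symplectic character of the Torelli group},
arXiv:1712.03606.

\bibitem{haint}
R.~Hain,
\textit{Infinitesimal presentations of the Torelli groups},
J.\ Amer.\ Math.\ Soc. 10 (1997), 597--651.

\bibitem{hain3}
R.~Hain,
\textit{Genus 3 mapping class groups are not K\"ahler},
J.\ Topol. 8 (2015), 213--246.

\bibitem{hain}
R.~Hain,
\textit{Johnson homomorphisms},
EMS Surv.\ Math.\ Sci. 7 (2020), 33--116.

\bibitem{hl}
R.~Hain, E.~Looijenga,
\textit{Mapping class groups and moduli spaces of curves},
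Proc.\ Sympos.\ Pure Math. 62, Part 2 (1997), 97--142.

\bibitem{harer}
J.~Harer,
\textit{The virtual cohomological dimension of the mapping class group of an orientable surface},
Invent.\ Math. 84 (1986), 157--176.

\bibitem{j}
D.~Johnson,
\textit{An abelian quotient of the mapping class group $\mathcal{I}_g$},
Math.\ Ann. 249 (1980), 225--242.

\bibitem{j3}
D.~Johnson,
\textit{The structure of the Torelli group III: The abelianization of $\mathcal{I}$},
Topology 24 (1985), 127--144.

\bibitem{kac}
V.~Kac,
\textit{Infinite Dimensional Lie Algebras}, third edition,
Cambridge University Press, 1990.

\bibitem{km}
N.~Kawazumi, S.~Morita,
\textit{The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes},
Math.\ Res.\ Lett. 3 (1996), 629--641.

\bibitem{KRW}
A.~Kupers, O.~Randal-Williams,
\textit{On the Torelli Lie algebra},
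Forum Math.\ Pi 11 (2023), Paper No. e13.

\bibitem{lindell}
E.~Lindell,
\textit{Abelian cycles in the homology of the Torelli group},
J.\ Inst.\ Math.\ Jussieu 22 (2023), 1703--1726.

\bibitem{macinic}
A.~M\u{a}cinic,
\textit{Cohomology rings and formality properties of nilpotent groups},
J.\ Pure Appl.\ Algebra 214 (2010), 1818--1826.

\bibitem{morita89}
S.~Morita,
\textit{Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I},
Topology 28 (1989), 305--323.

\bibitem{morita93}
S.~Morita,
\textit{Abelian quotients of subgroups of the mapping class group of surfaces},
Duke Math.\ J. 70 (1993), 699--726.

\bibitem{morita06}
S.~Morita,
\textit{Cohomological structure of the mapping class group and beyond},
Proc.\ Sympos.\ Pure Math. 74 (2006), 329--354.

\bibitem{mss}
S.~Morita, T.~Sakasai, M.~Suzuki,
\textit{The first Galois obstruction in the Johnson cokernel},
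arXiv:2608.17673.

\bibitem{NW}
F.~Naef, T.~Willwacher,
\textit{The Johnson homomorphism, embedding calculus and graph complexes},
arXiv:2602.09915.

\bibitem{ohh}
H.~Ohsugi, J.~Herzog, T.~Hibi,
\textit{Combinatorial pure subrings},
Osaka J.\ Math. 37 (2000), 745--757.

\bibitem{pty}
D.~Petersen, M.~Tavakol, Q.~Yin,
\textit{Tautological classes with twisted coefficients},
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er. 54 (2021), 1179--1236.

\bibitem{sakasai}
T.~Sakasai,
\textit{The Johnson homomorphism and the third rational cohomology group of the Torelli group},
Topology Appl. 148 (2005), 83--111.

\bibitem{san}
L.~J.~Santharoubane,
\textit{Cohomology of Heisenberg Lie algebras},
Proc.\ Amer.\ Math.\ Soc. 87 (1983), 23--28.

\bibitem{sullivan}
D.~Sullivan,
\textit{Infinitesimal computations in topology},
Publ.\ Math.\ IH\'ES 47 (1977), 269--331.

\end{thebibliography}

\end{document}
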